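# Kazhdan groups of area-preserving surface homeomorphisms are finite

Claude

*Autonomous unpublished manuscript*

## Introduction

Call a Borel probability measure on a surface *good* if it has no atoms and has full support. Normalized area is an example. Property (T) always refers to discrete groups.

**Theorem A.** Let a group Γ with Kazhdan's property (T) act on a compact connected surface S by homeomorphisms preserving a good measure. If the image of Γ in the mapping class group π₀Homeo(S) is finite, then the action factors through a finite group.

**Corollary B.** Let S be closed and orientable. Every action of Γ on S by homeomorphisms preserving a good measure has finite image in each of the following cases.

1. Γ has property (T), and S has genus 0, 1 or 2.
2. Γ is a lattice in a connected simple Lie group with finite centre and real rank at least 2, and S has any genus.

Part 2 is the area-preserving Zimmer conjecture on surfaces, for these lattices, with no differentiability assumption. In genus at least 3, I do not know whether the mapping class hypothesis in Theorem A can be dropped.

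One step of the proof also settles the Burnside problem for area-preserving diffeomorphisms of the sphere.

**Theorem C.** Every finitely generated torsion group of area-preserving homeomorphisms of S² has bounded exponent. If it consists of C^∞ diffeomorphisms, it is finite.

**Previous results.** Polterovich [P] and Franks–Handel [FH2] proved finiteness for smooth area-preserving actions of groups such as finite-index subgroups of SL(n,ℤ), n≥3. Brown–Fisher–Hurtado [BFH] and Brown–Damjanović–Zhang [BDZ] proved it for area-preserving C¹ actions of higher-rank lattices. For general Kazhdan groups, Zimmer [Zi] treated C¹ actions with a finite orbit. All these results require derivatives. Hurtado–Kocsard–Rodríguez Hertz [HKR] proved that a finitely generated group of area-preserving C^∞ diffeomorphisms of S² is finite if it has *bounded exponent*.

The recent preprint [T] also concerns property (T) and the Zimmer program. I have seen only excerpts, which discuss differentiable actions, so I cannot compare statements and I claim no priority for the differentiable case of Theorem A. To my knowledge, the case of homeomorphisms is new even for general finite-index subgroups of SL(3,ℤ), and so is the removal of the exponent hypothesis from [HKR].

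**Method.** The key idea comes from Franks and Handel [FH1]: a nontrivial area-preserving map of the sphere with three fixed points must twist. They detect the twist by using Brouwer theory to make recurrent orbits follow simple curves, and then applying recurrence and the Poincaré–Birkhoff theorem in annuli. We use the C⁰ form of this theory due to Le Calvez and Tal, and show that property (T) forbids twisting.

Property (T) trivializes the Gambaudo–Ghys cocycle [GG], which records how random points braid (§1). The difficulty is that twisting occurs at periodic points, which random points need not see. We bridge this gap with invariant random continua (§2), which exclude horseshoes (§3). Without horseshoes, twisting spreads to a set of positive measure (§4). This leaves only groups of pseudo-rotations, which we treat with the spectral norm (§5).

## 1. Cocycles

Write μ for normalized round area on S², and 𝓗 for the group of homeomorphisms preserving μ and orientation.

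We use the Oxtoby–Ulam theorem [OU]: two good measures on a compact surface that vanish on the boundary are related by a homeomorphism fixing the boundary and any given finite set.

A group Γ with property (T) is finitely generated and has finite abelianization. Its quotients and finite-index subgroups also have (T). We use two further standard facts [BHV].

* Normalized positive definite functions on Γ that converge pointwise to 1 converge uniformly.
* There are a finite set Σ⊂Γ and κ>0 such that, for every ergodic probability-preserving action and every u∈L²,

$$\kappa\operatorname{Var}(u)\le\max_{s\in\Sigma}\|u\circ s-u\|_2^2.\tag{1}$$

The next lemma is known; compare [AS].

**Lemma 1.** Let Γ have (T) and preserve a probability measure on a standard Borel space Ω. Let Λ be a countable free group, a countable free abelian group, or a closed orientable surface group. Then every measurable cocycle c:Γ×Ω→Λ is a coboundary.

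*Proof.* The group Λ is torsion-free and has a proper conditionally negative definite function ψ. The functions g↦∫exp(−tψ(c(g,ω)))dω are positive definite, so they converge uniformly to 1 as t→0. Hence some finite F⊂Λ contains c(g,ω) with probability at least 1/2, for every g.

Let Γ act on Ω×Λ through c. The element of least L² norm in the closed convex hull of the orbit of the indicator of Ω×{1} is invariant. It is nonzero, since its integral over Ω×F is at least 1/2. Its fibrewise maxima give an equivariant family of nonempty finite subsets of Λ over an invariant set of positive measure.

Being torsion-free, Λ acts freely on its nonempty finite subsets, so we can choose a point of each subset equivariantly. This trivializes c over an invariant set of positive measure. Exhaust Ω by such sets. ∎

Let Confₙ be the space of n-tuples of distinct points of S², n≥3, and fix P=(p₁,…,pₙ)∈Confₙ. A *marking* of ω∈Confₙ is an isotopy class, relative to P, of orientation-preserving homeomorphisms sending each pᵢ to ωᵢ.

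**Lemma 2.** Let Γ<𝓗 have (T) and preserve a probability measure on Confₙ. There is a measurable choice of markings with $m_{g\omega}=g\,m_\omega$ almost everywhere.

*Proof.* Any Borel choice gives a cocycle $m_{g\omega}^{-1}g\,m_\omega$ into the pure mapping class group of (S²,P). By the Birman exact sequence, this group has a finite normal series with free quotients. Apply Lemma 1 to the quotients in turn. ∎

**Throughout §§2–4, Γ<𝓗 has property (T).**

## 2. Invariant random continua

For a continuum C⊂S² and points x,y, put

$$w(C,x,y)=\sup\{\operatorname{dist}(c,C): c\text{ a path from }x\text{ to }y\}.$$

This function is 1-Lipschitz in each variable, using the Hausdorff metric for C. It is positive exactly when x and y lie in the same component of S²∖C. Let Z be the compact Γ-space of tuples (C,z,x,y) with z∈C.

**Proposition 3.** For every nonempty open V⊂(S²)³ and every d>0, some Γ-invariant probability measure on Z gives positive mass to

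$$\{(z,x,y)\in V,\quad 0<w(C,x,y)<d\}.$$

*Proof.* **Step 1: central triangles.** Give S²∖P a complete hyperbolic metric of finite area, with universal cover ℍ. Let Θ be the connected manifold of three-element subsets of ∂ℍ.

Fix a marked configuration ω and a triangulation of S² with vertex set ω. Pull the triangulation back by the marking and lift it to ℍ. Each lifted triangle has three ideal vertices, which depend only on the isotopy class of the marking. Straightening the edges gives a locally finite tessellation by ideal triangles.

Call a lifted triangle *central for* θ∈Θ if none of the three open arcs between its vertices contains two points of θ. We need three facts.

(a) *If two lifted triangles, possibly from different triangulations with vertex set ω, are central for the same θ, then the corresponding closed triangles in S² intersect.*

Otherwise the lifts have disjoint closures in the closed disc. The vertices of each then lie in one open arc of the other, and these two arcs cover ∂ℍ. One of them contains two points of θ, a contradiction.

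(b) *For a fixed triangulation, the sets {θ : Δ is central for θ} are closed, have nonempty interior, and form a locally finite cover of Θ.*

The first two assertions are immediate. In the disc model, only finitely many straightened edges have Euclidean diameter above any given positive bound. This gives local finiteness. To find a central triangle, start anywhere and repeatedly cross the edge facing an arc that contains two points of θ. These arcs are nested, and they would shrink to a point if the process did not stop.

(c) *There is θ₀ such that, in every triangulation, every triangle central for θ₀ has a vertex over ω₁.*

Use the upper half-plane, with ∞ a cusp over p₁ whose stabilizer is generated by u↦u+1. Take θ₀={∞,0,2}. A triangle without the vertex ∞ has its vertices in an interval of length at most 1, so it is not central.

**Step 2: almost equivariant continua.** Take n large. For μⁿ-almost every ω, project the boundary of its convex hull in ℝ³ to S² from the barycentre of ω. This gives a triangulation $\mathcal T_\omega$. Its mesh e(ω) satisfies ∫e dμⁿ→0 as n→∞.

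Choose a compact V′⊂V consisting of triples of distinct points, with c=μ³(V′)>0. Decrease d so that w({z},x,y)≥d on V′.

The ergodic components of μⁿ that give mass at least c/2 to {(ω₁,ω₂,ω₃)∈V′} have total weight at least c/2. We can therefore choose such components λₙ with ∫e dλₙ→0. Use Lemma 2 to choose equivariant markings for λₙ.

Fix a path θₜ, t≥0, that starts at θ₀ and is dense in Θ. Let Cₜ(ω) be the union of those closed triangles of $\mathcal T_\omega$ that have a lift central for some $\theta_{t'}$ with t′≤t.

By (b), every triangle central at a time sufficiently near t is central at time t. Together with (a)–(c), this shows:

* C₀(ω) is connected, contains ω₁, and lies within e(ω) of ω₁;
* t↦Cₜ(ω) is an increasing, right-continuous step function, eventually equal to S²;
* every triangle added at a jump meets an earlier triangle.

Thus Cₜ(ω) is a continuum, and its jumps have Hausdorff size at most e(ω).

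For s∈Γ, apply (a) to the triangulations $s\mathcal T_\omega$ and $\mathcal T_{s\omega}$. Equivariance of the markings gives

$$d_H\big(sC_t(\omega),C_t(s\omega)\big)\le\operatorname{mesh}(s\mathcal T_\omega)+e(s\omega).\tag{2}$$

The right side does not depend on t. It tends to zero in λₙ-probability, because s is uniformly continuous.

**Step 3: the limit.** Consider t↦∫w(Cₜ(ω),ω₂,ω₃)dλₙ. This function starts at a value at least cd/2−o(1), decreases to zero, and has jumps of size o(1). Choose times tₙ at which its values converge to cd/4.

Let ν be a subsequential limit of the laws of $(C_{t_n}(\omega),\omega_1,\omega_2,\omega_3)$. By (2), ν is invariant. Also by (2), inequality (1) for λₙ passes to the limit for continuous functions on Z. By density it holds on L²(ν), so ν is ergodic. (This is the argument of Glasner–Weiss [GW].)

The set {w>0} is invariant and ∫w dν=cd/4. Hence w>0 almost everywhere, and ν(w≥d)≤c/4. Since V′ is closed, the event (z,x,y)∈V′ has mass at least c/2. The proposition follows. ∎

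## 3. Excluding horseshoes

We recall equivariant Brouwer theory. Let g∈𝓗. By [BCL2], an isotopy from the identity to g that fixes a finite set is homotopic, relative to that set, to a *maximal* isotopy I. Write Fix(I) for the set of points fixed throughout I, and dom(I) for its complement.

By [L], dom(I) has an oriented nonsingular foliation such that each trajectory of I is homotopic in dom(I), relative to its endpoints, to a path crossing the leaves from right to left. Concatenating these paths along the full orbit of x gives its *transverse trajectory*.

Let π:X→M be the universal cover of a component M of dom(I). Then X is a plane, and I determines a lift g̃ commuting with deck transformations. For ξ∈X, let L(ξ) and R(ξ) be the closed half-planes to the left and right of the leaf through ξ. They satisfy

$$\tilde g\,L(\xi)\subset\operatorname{int}L(\xi),\qquad \tilde g^{-1}R(\xi)\subset\operatorname{int}R(\xi).$$

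No leaf in S² is a closed curve, since such a leaf would bound a closed disc that g maps into its own interior. Hence no nontrivial deck transformation preserves a leaf.

A transverse trajectory has a *transverse self-intersection* if there are a lift γ, a deck transformation T≠1, and parameters a<t<b and a′<s<b′ with the following properties. The points γ(t) and Tγ(s) lie on one leaf, and

$$R(\gamma(a)),\quad R(T\gamma(a')),\quad L(\gamma(b)),\quad L(T\gamma(b'))\tag{3}$$

are pairwise disjoint and occur in this cyclic order at infinity, up to reversal.

Le Calvez and Tal [LT2] showed that this configuration produces a horseshoe. We adapt their construction to contradict Proposition 3.

**Proposition 4.** For g∈Γ, no transverse trajectory has a transverse self-intersection.

*Proof.* Suppose one does.

**Step 1: sinks and sources.** We have s≠t, since T preserves no leaf. Replacing T by its inverse if necessary, assume s<t. There is a T-invariant transverse line β crossing exactly the leaves met by the arcs Tᵏγ[s,t]. Let A be the open union of these leaves.

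The frontier leaves of A bound pairwise disjoint closed half-planes disjoint from A. The left sides of leaves in A are nested, and so are their right sides. Hence (3) forces γ to leave A in both time directions. It comes from a complementary half-plane H⁻, which is the right side of a leaf. It ends in another, H⁺, which is the left side of a leaf.

Shrinking half-planes preserves their cyclic order. So H⁻,TH⁻,H⁺,TH⁺ occur in this cyclic order.

The complementary half-planes on each side of β are linearly ordered by the feet of disjoint arcs joining them to β through A. Since T acts properly, the translates TᵏH of one of them pass every other one as k→±∞.

If H⁻ and H⁺ were on opposite sides of β, the cyclic order would be H⁻,TH⁻,TH⁺,H⁺. They are therefore on the same side, and their translates alternate. Enumerate these translates in order as Hᵢ, i∈ℤ, with THᵢ=Hᵢ₊₂. The translates of H⁺, called *sinks*, receive the even indices. Those of H⁻, called *sources*, receive the odd indices.

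The cyclic order above shows that the indices of H⁻ and H⁺ differ by at least 3. After possibly reversing the enumeration and inverting T, we obtain r≥1 and an odd ℓ≥3 such that:

1. g̃ maps each sink into its interior, and g̃⁻¹ maps each source into its interior.
2. $\tilde g^rH_i$ meets $H_{i+\ell}$ for every odd i.
3. If i<j<k<l, every closed connected set containing Hᵢ∪Hₖ meets every closed connected set containing Hⱼ∪Hₗ.
4. Each point of M has a disc neighbourhood all of whose lifts meet at most one sink and at most one source.

Property 2 holds because γ passes through an orbit of g̃. Property 3 expresses the cyclic order. Property 4 holds because leaves meeting one flow box have nested sides.

The *basin* Uᵢ of Hᵢ is the union of all its iterates. Basins are open. Different sinks have disjoint basins, as do different sources.

**Step 2: links multiply.** Call a path or continuum in X a *link* if it avoids all sources and meets two different sinks. The map g̃ sends links to links.

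Suppose a link K meets sinks Hᵢ and Hⱼ, with i<j. Apply property 3 to

$$H_i\cup K\cup H_j\qquad\text{and}\qquad H_{j-1}\cup\tilde g^{-r}H_{j-1+\ell}.$$

The second set is connected by property 2. We conclude that

$$\tilde g^rK\text{ meets the third sink }H_{j+\ell-1}.\tag{4}$$

Apply this repeatedly to forward iterates. A continuum that avoids the sources and meets the sink basins Uᵢ,Uⱼ, with i<j, must then meet $U_{j+k(\ell-1)}$ for every k≥0.

**Step 3: a rectangle.** By property 3, the sets $\tilde g^rH_1\cup H_{1+\ell}$ and $\tilde g^rH_3\cup H_{3+\ell}$ intersect. Using T-equivariance, it follows that g̃ʳH₁ meets two sinks. It contains no sink, so its boundary line meets both. By (4), the line g̃²ʳ(∂H₁) meets three sinks. This line lies in U₁ and avoids the sources.

Consider a subarc of this line that joins two different sinks and otherwise avoids the sinks. It is disjoint from its T-translate, so by property 3 it joins consecutive sinks Hᵢ,Hᵢ₊₂. Such subarcs occur for at least two values of i. Translating them gives arcs h,h′ from H₀ to H₂ that lie in different source basins.

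Together with arcs of ∂H₀ and ∂H₂, the arcs h,h′ bound a closed rectangle Q. It avoids the sources and the interiors of the sinks, since these sets are connected, unbounded, and disjoint from ∂Q.

Now replace every sink by its g̃-image, and r by r+1. The basins are unchanged, and properties 1–4 and Step 2 still hold. The rectangle Q now avoids all sinks and sources. Its vertical sides lie in different sink basins, and its horizontal sides lie in different source basins. This situation is symmetric under replacing g by g⁻¹ and i by 1−i.

**Step 4: a grid.** By Step 2, there are infinitely many sink basins that each meet every continuum joining the vertical sides in Q. By planar duality, each of them contains an arc joining the horizontal sides in Q. The symmetric statement holds for source basins.

Let n bound the cardinality of the fibres of π|Q, and put N=7n+6. Choose vertical crosscuts $v_0,\dots,v_N$, in order, in distinct sink basins. Choose horizontal crosscuts h₀,…,h₆, in order, in distinct source basins. In each family, take the first and last arcs to be the sides of Q. Fix m≥0 such that every g̃ᵐvᵢ lies in a sink and every g̃⁻ᵐhⱼ lies in a source.

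Choose a continuous ψ=(ψ₁,ψ₂):Q→[0,N]×[0,6] with ψ₁⁻¹(i)=vᵢ and ψ₂⁻¹(j)=hⱼ. Put

$$O=\psi^{-1}\big((2,N-2)\times(2,4)\big).$$

Some subarc of h₃ inside O contains points ξ₀,…,ξₙ with ψ(ξₖ)=(7k+3,3). The n+1 rectangles Wₖ=ψ₁⁻¹[7k,7k+6] are disjoint, so π(ξ₀)∉π(Wₖ) for some k. For this k, put W=Wₖ and

$$O'=\psi^{-1}\big((7k+2,7k+4)\times(2,4)\big).$$

Every continuum in Q from O to ∂Q, or from O′ to ∂W, meets two of the vᵢ or two of the hⱼ.

Since π(Q)≠S², we can choose d>0 and a nonempty open V⊂(S²)³ such that every (z,x,y)∈V satisfies:

* z∉π(Q), x∈π(O′) and y∉π(W);
* some path from x to y has its d-neighbourhood inside π(O).

Indeed, it suffices to take x near π(ξₖ) and y near π(ξ₀).

**Step 5: recurrence.** Apply Proposition 3 to V and d, and let ν be the resulting invariant law of C. The sets considered below are analytic, hence measurable.

Let 𝒰 be the set of continua whose preimage in X contains a link. Since g𝒰⊂𝒰, invariance of ν gives:

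(α) For almost every C, if gᵐC∈𝒰 then g⁻ᵐC∈𝒰.

For a path c in M, let k(c) be the largest number of non-overlapping subpaths that each have a lift which is a link. This number is finite by property 4 and compactness. By (4), k(gʳc)≥2k(c).

If x,y lie in one component of M∖C, let k(C,x,y) be the minimum of k(c) over paths joining them in M∖C. This function is finite on its g-invariant domain, and it at least doubles under gʳ. By Poincaré recurrence for ν×μ×μ, it vanishes almost everywhere. Applying this to gᵐ(C,x,y) gives:

(β) For almost every C, almost every pair of points in one component of M∖C is joined in M∖C by a path none of whose lifts has a subpath in Q meeting two of the vᵢ.

**Step 6: the contradiction.** Choose (C,z,x,y) with (z,x,y)∈V and 0<w(C,x,y)<d, such that C satisfies (α), (β) and their symmetric versions.

Since w<d, the continuum C meets π(O). Every component of π⁻¹(C)∩Q reaches ∂Q. Otherwise some nonempty relatively clopen subset would lie in int Q. Its projection would be clopen in C and hence equal to C, contradicting z∉π(Q).

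Thus π⁻¹(C)∩Q contains a continuum meeting two of the vᵢ or two of the hⱼ. By symmetry, assume the former. Then gᵐC∈𝒰, so by (α) there is a link K in π⁻¹(g⁻ᵐC).

We claim that every path c in Q meeting two of the hⱼ meets π⁻¹(C). The path g̃⁻ᵐc avoids the sinks and meets two sources Hₖ,Hₗ, with k<l. Translate K by a power of T so that it meets sinks Hᵢ and Hₖ₊₁ with i<k. By property 3, K meets g̃⁻ᵐc. This proves the claim.

Since w>0, some path joins x to y outside C. An initial segment of it stays in M and ends outside π(W). So there is a nonempty open set of pairs (x′,y′) that lie in one component of M∖C and satisfy x′∈π(O′), y′∉π(W).

Take such a pair and a joining path given by (β), and lift the path starting in O′. Up to its first arrival at ∂W, the lift meets two of the vᵢ or two of the hⱼ. The first possibility contradicts (β), and the second contradicts the claim. ∎

## 4. Excluding twist

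A point is *birecurrent* if it is recurrent in both time directions. Almost every point is birecurrent. We use two published results.

**Simple loops** [LT1, Proposition 2 and §4]. On S², if the transverse trajectory of a birecurrent point has no transverse self-intersection, then it is equivalent to a path running periodically around a simple transverse loop. Equivalence means that suitable lifts cross the same leaves.

**Poincaré–Birkhoff** (Franks, Le Calvez; see [BCL1, §2.3]). Let f∈𝓗 fix p and q, and choose an isotopy fixing them. A recurrent point x of the annulus S²∖{p,q} has *rotation number* ρ∈[−∞,∞] if its winding up to time k, divided by k, tends to ρ whenever |k|→∞ and fᵏx→x. Every rational strictly between two rotation numbers is the rotation number of a periodic point.

**Lemma 5.** Let I be a maximal isotopy of g∈Γ. Every a∈dom(I) has a disc neighbourhood D⊂dom(I) with the following property. For each birecurrent x∈D there is a simple transverse loop σ such that every segment of the trajectory of x between two visits to D, closed up in D, is freely homotopic in dom(I) to a positive power of σ.

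*Proof.* Choose a flow box D with a lift D̃ so small that every leaf meeting D̃ has g̃D̃ strictly on its left and g̃⁻¹D̃ strictly on its right. A lifted trajectory through a point x̃∈D̃ then crosses every leaf meeting D̃.

Proposition 4 and the simple-loop theorem give σ. The lifted trajectory crosses the same leaves as a lift σ̃. Let T be the deck transformation corresponding to one positive turn along σ̃. Each leaf meets σ at most once, because σ separates S² and all crossings have the same direction.

Suppose g̃ᵏx̃∈T′D̃, where k>0 and T′ is a deck transformation. The leaf through g̃ᵏx̃ and its T′⁻¹-translate both cross σ̃, so T′=Tʲ for some j. The former leaf lies to the left of all leaves meeting D̃, so j>0. The same argument applies starting from any visit to D. ∎

Identify S² with the Riemann sphere. For {p,q}∩{a,b}=∅, let τ(g;p,q;a,b) be the change of

$$\frac1{2\pi}\arg\frac{(a-p)(b-q)}{(a-q)(b-p)}$$

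as the four points follow an isotopy from the identity to g. It does not depend on the isotopy, because π₁Homeo₊(S²) is finite. It is a cocycle in g, continuous in the points, and symmetric under exchanging the two pairs. It is also additive:

$$\tau(g;p,q;a,b)+\tau(g;p,q;b,c)=\tau(g;p,q;a,c).$$

If the isotopy fixes p=0 and q=∞, then τ is the winding of a minus the winding of b.

**Lemma 6.** If g∈Γ fixes distinct points p,q,a, then a has a neighbourhood D such that

$$|\tau(g^k;p,q;x,a)|\le k\qquad\text{whenever }k\ge1\text{ and }x,g^kx\in D.$$

*Proof.* Choose an isotopy I₀ fixing p=0 and q=∞ along which a has winding zero. Compose it with a full turn in either direction, and pass to maximal isotopies I₊ and I₋. The point a winds ±1 times under these, so it lies in both domains.

Take a small round disc D′ about a inside both neighbourhoods given by Lemma 5. Take a disc D about a with D∪gD⊂D′.

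Let x∈D be birecurrent. When gᵏx∈D′, let nₖ be the winding number of its I₀-trajectory up to time k, closed up in D′. By continuity, n₁=0. Lemma 5 for I₊ shows that all the numbers nₖ+k have the same sign, so they are positive. Likewise all nₖ−k are negative. Thus |nₖ|≤k−1.

Since τ differs from nₖ by less than 1, the bound holds for birecurrent x. It extends to all x by density and continuity. ∎

**Theorem 7.** Every nontrivial f∈Γ has exactly two fixed points.

*Proof.* The Lefschetz theorem gives one fixed point. Brouwer's theorem and recurrence give another in its complement. Suppose there are at least three.

For periodic points with a common period k, put ρ(p,q;a,b)=τ(fᵏ;p,q;a,b)/k. The Poincaré–Birkhoff theorem, applied to fᵏ, gives:

(∗) If ρ(p,q;a,b)≠0, then ρ(p,q;a′,b) takes infinitely many values as a′ ranges over periodic points.

**Step 1: some ρ is nonzero.** Take a maximal isotopy I of f fixing three points, and a disc D as in Lemma 5. Each side of a simple transverse loop contains a point of Fix(I). We may choose these two points from a fixed countable dense subset of Fix(I).

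Hence there are p,q∈Fix(I) such that, for a positive-measure set of x∈D, every return loop winds at least once positively in S²∖{p,q}. Apply the ergodic theorem for the first-return map to this winding number and to the return time, which is integrable. Almost every such x has rotation number in (0,∞].

A third point of Fix(I) has rotation number zero. Poincaré–Birkhoff now gives periodic points a,b with ρ(p,q;a,b)≠0.

**Step 2: twisting points lie in disjoint invariant open sets.** Call two periodic points *apart* if some power of f fixes both and preserves disjoint open sets containing them. We claim that, for any four periodic points, ρ(p,q;a,b)≠0 implies that a and b are apart.

Choose a power g fixing the four points with |τ(g;p,q;a,b)|≥3. Take open neighbourhoods $D_a,D_b$ from Lemma 6. If their g-orbits intersect, there is a recurrent $x\in D_a$ with $g^lx\in D_b$ for some l∈ℤ.

Let k→∞ with gᵏx→x. Omitting p,q from the notation, the cocycle identity gives

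$$\tau(g^k;g^lx,a)-\tau(g^k;x,a)=\tau(g^l;g^kx,a)-\tau(g^l;x,a)\longrightarrow0.$$

Additivity and Lemma 6 then give 3k≤|τ(gᵏ;a,b)|≤2k+o(1), which is impossible. This proves the claim.

**Step 3: choosing four points.** Take p,q from Step 1. By (∗), there is an infinite set E of periodic points with ρ(p,q;a,a′)≠0 for all distinct a,a′∈E.

At most one point of E fails to be apart from p. Indeed, take distinct a,a′∈E. By symmetry and (∗), there is a periodic p′∉{p,a,a′} with

$$0\ne\rho(p',q;a,a')=\rho(p',q;a,p)+\rho(p',q;p,a').$$

By Step 2, a or a′ is apart from p. The same argument applies to q.

We obtain a₁=p, a₂=q and a₃,a₄∈E such that each of a₁,a₂ is apart from each of a₃,a₄. Choose a power g that fixes them, preserves the corresponding open sets, and satisfies |τ(g;a₁,a₂;a₃,a₄)|≥5.

Take small round discs Dᵢ about aᵢ with disjoint closures, such that Lemma 6 holds on Dᵢ with the opposite pair as poles. The sets $O_i=\bigcup_{k\in\mathbb Z}g^kD_i$ are open and connected. If the discs are small enough, Oᵢ∩Oⱼ=∅ for i≤2<j.

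**Step 4: twist on a set of positive measure.** Suppose xᵢ,gᵏxᵢ∈Dᵢ for all i. Expand τ(gᵏ;x₁,x₂;x₃,x₄) by additivity about the points aᵢ. The expansion consists of:

* a main term of absolute value at least 5k;
* four terms bounded by k, by Lemma 6;
* four mixed terms ±τ(gᵏ;xᵢ,aᵢ;xⱼ,aⱼ), with i≤2<j.

To bound a mixed term, let Δ(σ;u,v) be the change of arg((z−u)/(z−v))/2π as z follows a path σ. For σ joining aᵢ to xᵢ in Dᵢ, following an isotopy gives

$$\tau(g^k;x_i,a_i;x_j,a_j)=\Delta(g^k\sigma;g^kx_j,a_j)-\Delta(\sigma;x_j,a_j).$$

A loop in Oᵢ has the same winding number about all points of the connected set Oⱼ. We may therefore replace gᵏσ by a path in Dᵢ with the same endpoints. Both terms on the right then have absolute value at most 1/2. Consequently,

$$|\tau(g^k;x_1,x_2;x_3,x_4)|\ge k-4.\tag{5}$$

On (Conf₄,μ⁴), the cocycle τ differs from an integer-valued cocycle by the coboundary of a Borel branch of the argument. By Lemma 1, τ(gᵏ;x)=u(gᵏx)−u(x) for some measurable real function u.

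For large B, the set (D₁×D₂×D₃×D₄)∩{|u|≤B} has positive measure. Almost every point of it returns at arbitrarily large times k, and |τ(gᵏ;x)|≤2B at those times. This contradicts (5). ∎

## 5. Groups of pseudo-rotations

This section does not use property (T).

**Theorem 8.** Suppose every nontrivial element of G<𝓗 has exactly two fixed points. Then either G has bounded exponent, or there is a homomorphism G→O(3) with abelian kernel.

We use the Oh–Schwarz spectral norm, a conjugation-invariant norm on Ham(S²). Seyfaddini [S] proved that it is C⁰-continuous. Since Ham(S²) is dense in 𝓗, it extends to a continuous conjugation-invariant pseudonorm ‖·‖ on 𝓗.

For the rotation $R_\alpha$ through α turns,

$$\|R_\alpha\|=\operatorname{dist}(\alpha,\mathbb Z).$$

This is the standard computation. For 0<|α|<1, the generating height function has only the poles as one-periodic orbits, and its spectral length is their action difference |α|. Since π₁Ham(S²)=ℤ/2, for 0<α<1 the two homotopy classes of paths to $R_\alpha$ are the rotations through α and α−1.

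**Lemma 9.** On G, the pseudonorm is a norm and satisfies

$$\|f^k\|=\operatorname{dist}(k\|f\|,\mathbb Z)\qquad(k\in\mathbb Z).\tag{6}$$

*Proof.* A finite-order element is conjugate in 𝓗 to a rotation, by Kerékjártó's theorem and Oxtoby–Ulam on the quotient sphere.

An infinite-order f∈G has only two periodic points. By [BCL1], it has a unique rotation number α, which is irrational. Since fᵏ has rotation number kα, it suffices to prove ‖f‖=dist(α,ℤ).

Choose p/q<α<p′/q′ with qp′−pq′=1 and q,q′ large. The line translation theorem [BCL1] gives an arc between the fixed points whose iterates of orders 0,…,q+q′−1 have disjoint interiors and the same cyclic order as for $R_\alpha$. After a small perturbation, these arcs have measure zero.

As for the rotation, the complementary sectors form two towers under f, of heights q′ and q. Their respective sector areas A,A′ satisfy q′A+qA′=1.

Put α′=(p+A)/q. Then qα′−p=A and p′−q′α′=A′. So the meridians at longitudes kα′ cut out sectors with the same order and areas. By Schoenflies and Oxtoby–Ulam, some h∈𝓗 carries our arcs to these meridians. The map

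$$u=R_{\alpha'}^{-1}hfh^{-1}$$

preserves each of them except possibly the last. The preserved meridians cut S² into sectors of area at most δ=1/q+1/q′.

Number the preserved meridians cyclically. By Oxtoby–Ulam in each sector, some u₁∈𝓗 agrees with u on the odd meridians and with the identity on the even ones. Each of u₁ and u₁⁻¹u fixes pointwise a family of meridians cutting out sectors of area at most 3δ.

Any such map v has norm o(1) as δ→0, uniformly in v. To see this, identify each sector with a round disc, preserving area, and conjugate by homotheties. This approximates v uniformly by maps supported in disjoint closed discs of area at most 3δ. Disjoint discs with the same areas and with diameters o(1) can be placed along a thin spiral ribbon filling S². By Oxtoby–Ulam, the approximating maps are therefore conjugate in 𝓗 to maps that are o(1)-close to the identity. Continuity and conjugation invariance give the assertion.

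Hence ‖u‖→0 as q,q′→∞. Since α′→α, we obtain ‖f‖=dist(α,ℤ). ∎

The next estimate is a local version of the random-walk argument of Polymath [PM].

**Lemma 10.** In any group with a conjugation-invariant norm satisfying (6),

$$\|xyx^{-1}y^{-1}\|\le50\,\|x\|\,\|y\|^{1/2}\qquad\text{whenever }\|x\|\le\|y\|.$$

*Proof.* Let c=xyx⁻¹y⁻¹. Since ‖c‖≤2‖x‖, we may assume 0<‖y‖≤1/32. Put F(m,k)=‖xᵐcᵏ‖.

For g=xᵐcᵏ, write g=xa and y⁻¹gy=bx⁻¹, where

$$a=x^{m-1}c^k,\qquad b=y^{-1}x^mc^{k-1}xy.$$

Then ‖a‖=F(m−1,k) and ‖b‖=F(m+1,k−1). The element gⁿ is within n‖a‖ of xⁿ, and within n‖b‖ of yx⁻ⁿy⁻¹. Therefore

$$\|g^{2n}\|\le n(\|a\|+\|b\|)+2\|y\|.$$

If 0<‖g‖≤1/4, take n=⌊1/(4‖g‖)⌋, which is at least 1/(8‖g‖). By (6),

$$(1-8\|y\|)F(m,k)\le\tfrac12\big(F(m-1,k)+F(m+1,k-1)\big).$$

This also holds when ‖g‖=0.

Put N=⌊1/(32‖y‖)⌋, and iterate this inequality 2N times starting from (0,N). All elements encountered have norm at most 4N‖x‖≤1/8. The final position is (J,−J/2), where J is a sum of 2N independent random signs. Since (1−8‖y‖)²ᴺ≥1/2 and F(0,N)=N‖c‖,

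$$\tfrac12N\|c\|\le\mathbb E\,F(J,-J/2)\le2\|x\|\,\mathbb E|J|\le2\sqrt{2N}\,\|x\|.$$

The lemma follows from N≥1/(64‖y‖). ∎

*Proof of Theorem 8.* If the norms of nontrivial elements are bounded below, (6) bounds their orders. So assume there are gₙ∈G with 0<‖gₙ‖→0.

**Step 1: circles.** Let Ĝ be a metric ultrapower of G: the group of sequences in G, modulo those whose norms tend to zero along a fixed nonprincipal ultrafilter. It is complete, contains G, and satisfies (6). In particular, the closure of every cyclic subgroup is finite or a circle.

Let 𝔤 be the set of Lipschitz homomorphisms X:ℝ→Ĝ. Put $|X|=\lim_{t\to0}\|X(t)\|/|t|$, which exists by subadditivity. By (6),

$$\|X(t)\|=\operatorname{dist}(t|X|,\mathbb Z).$$

So every nontrivial X has a circle as its image. One such X is $X(t)=(g_n^{\lfloor t/\|g_n\|\rfloor})_n$.

Every circle subgroup T of Ĝ is its own centralizer. Indeed, if g commutes with T, the closed group they generate is a quotient of T×T or of T×ℤ/m. It therefore has a dense cyclic subgroup, so it is a circle and equals T.

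**Step 2: a Lie algebra.** For X,Y∈𝔤, put u(t)=X(t)Y(t). Lemma 10 gives $d(u(kt),u(t)^k)=O_k(|t|^{3/2})$ for each integer k. Hence

$$(X+Y)(t):=\lim_{n\to\infty}u(t/2^n)^{2^n}$$

converges locally uniformly, and differs from u(t) by $O(|t|^{3/2})$. The limit is continuous and satisfies (X+Y)(kt)=(X+Y)(t)ᵏ, so it is a homomorphism. It is Lipschitz with constant at most |X|+|Y|.

Bi-invariance gives d(X(t),Y(t))≤n·d(X(t/n),Y(t/n)). Thus elements of 𝔤 that agree up to o(t) are equal. It follows that this addition, with scalar multiplication by reparametrization, makes 𝔤 a normed vector space. The same inequality gives d(X(t),Y(t))≤|t||X−Y|, and so completeness of Ĝ implies completeness of 𝔤.

Conjugation defines linear isometries $\operatorname{Ad}_g$ of 𝔤. By Lemma 10,

$$\|\operatorname{Ad}_g-1\|\le50\|g\|^{1/2}.$$

Hence $\operatorname{Ad}_{X(t)}=e^{t\operatorname{ad}X}$ for a bounded operator ad X. By the Lie–Trotter formula, ad X is linear in X.

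Put [X,Y]=(ad X)Y. This bracket is alternating, and it is bounded because it is bounded in each variable. Every $\operatorname{Ad}_g$ preserves it, so differentiation gives the Jacobi identity. By Step 1,

$$X\ne0\text{ and }[X,Y]=0\quad\Longrightarrow\quad Y\in\mathbb RX.\tag{7}$$

**Step 3: dim 𝔤≤3.** This is the classical root-space argument. Take X with |X|=1. Then $e^{\operatorname{ad}X}=1$. Since ad X is bounded, the complexification of 𝔤 is a finite sum of eigenspaces 𝔤ₘ, with eigenvalues 2πim, m∈ℤ. By (7), 𝔤₀=ℂX.

Suppose there are other eigenspaces. Take the least j>0 with 𝔤ⱼ≠0, and a nonzero E∈𝔤ⱼ. Its real and imaginary parts are linearly independent, so by (7) the bracket [E,Ē] is a nonzero multiple of X. The subspace

$$\mathbb C\bar E\oplus\mathbb CX\oplus\bigoplus_{m>0}\mathfrak g_m$$

is invariant under the subalgebra spanned by E,Ē,X.

Let E′∈𝔤ₘ with m>0. The submodule generated by Ē and E′ contains E. It is finite-dimensional by the Poincaré–Birkhoff–Witt theorem, because ad E and ad Ē are nilpotent. On it, ad X has trace zero, being a multiple of a commutator. Its only negative weight is −j, with multiplicity one, so its positive-weight part is exactly ℂE. Thus E′∈ℂE, and dim 𝔤=3.

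In either case, Ad maps G into the linear isometry group of a normed space of dimension at most 3. This compact group embeds in O(3). The kernel centralizes a circle, so it lies in that circle and is abelian. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** Pass to a finite-index subgroup and then to its image. We may thus assume that Γ acts faithfully by maps isotopic to the identity. By doubling along the boundary and taking the orientation cover, we may also assume that S is closed and orientable.

*Positive genus.* In genus at least 2, the identity lifts give an action of Γ on the universal cover that commutes with deck transformations. On the torus, the mean rotation vector is a homomorphism Γ→ℝ²/ℤ², so it has finite image. Pass to its kernel and use the lifts with zero mean displacement.

A Borel fundamental domain expresses the lifted action as a cocycle into π₁(S). By Lemma 1, there is a measurable fundamental domain that is Γ-invariant modulo null sets. Give its deck translates positive weights with sum 1. This produces an invariant good measure on the plane, and hence on its one-point compactification S².

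Every lifted element has a fixed point in the plane, by recurrence and Brouwer's theorem. The deck translates of that point give infinitely many fixed points. By Oxtoby–Ulam and Theorem 7, every lifted element is the identity.

*The sphere.* By Oxtoby–Ulam, assume Γ<𝓗. Theorem 7 allows us to apply Theorem 8.

Suppose first that Γ maps to O(3) with abelian kernel. Zimmer [Zi] proved that every homomorphism from a discrete Kazhdan group to SO(3), and hence to O(3), has finite image. The kernel then has finite index, so it has (T). Being abelian, it is finite, and so is Γ.

Otherwise Γ has bounded exponent. By the solution of the restricted Burnside problem [Ze], its finite quotients have bounded order. It therefore has a finite-index subgroup Γ₀ with no nontrivial finite quotient. Finitely generated linear groups are residually finite, so Γ₀ has no nontrivial finite-dimensional unitary representation. Consequently, all its ergodic probability-preserving actions are weakly mixing.

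Suppose Γ₀≠1. Its finite orbits are fixed points, and there are at most two of those. So μ has a non-atomic Γ₀-ergodic component λ. The measure λ⁵ is ergodic and is carried by Conf₅.

Choose equivariant markings by Lemma 2, and let σ exchange the first two coordinates. The mapping class

$$b(\omega)=m_{\sigma\omega}^{-1}m_\omega$$

is Γ₀-invariant, hence almost everywhere equal to a constant b. Since b(σω)=b(ω)⁻¹, we have b²=1. Moreover, b exchanges p₁ and p₂ and fixes p₃,p₄,p₅.

By Nielsen realization for cyclic groups, b is represented by an automorphism of some conformal structure on S². This is a nontrivial Möbius map with three fixed points, which is impossible. Thus Γ₀=1, and Γ is finite. ∎

**Proof of Corollary B.** We check that the image in the mapping class group is finite. In genus 0 that group is finite, and in genus 1 it is virtually free. In genus 2, by Birman–Hilden, it maps with finite kernel to the mapping class group of a sphere with six marked points, which is virtually an iterated extension of free groups. None of these groups contains an infinite Kazhdan subgroup.

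The lattices in part 2 have (T), and their homomorphisms to mapping class groups have finite image by Kaimanovich–Masur and Farb–Masur [FM]. ∎

**Proof of Theorem C.** Pass to the orientation-preserving subgroup G. By Kerékjártó's theorem, each nontrivial element has exactly two fixed points, so Theorem 8 applies.

In its second alternative, the image in O(3) is finite by Schur's theorem on finitely generated torsion linear groups. The kernel is then a finitely generated abelian torsion group, so G is finite. In both alternatives, therefore, G has bounded exponent. The statement about diffeomorphisms now follows from [HKR]. ∎
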